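\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\sign}{sign}

\title[Reverse Bernstein inequality and abelian super-expanders]{The reverse Bernstein inequality on quotients of the hypercube, and abelian super-expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mendel and Naor asked for a reverse Bernstein inequality in vector-valued tail spaces. It would make the quotient of the hypercube by a good code an expander with respect to every $K$-convex Banach space. On the full tail space the inequality is now known to be false. We show that it is true on the quotient, provided that the code is chosen correctly. For each $\eps>0$ we construct linear codes $C_n\subset\F_2^n$ of dimension at least $(1-\eps)n$ such that
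\[
\|\Delta f\|_{L^p(X)}\ge c(X,p,\eps)\,n\,\|f\|_{L^p(X)}
\]
for every $K$-convex space $X$, every $1<p<\infty$, and every $f$ with spectrum in $C_n\setminus\{0\}$. Both assumptions, on $X$ and on $p$, are necessary. Consequently, every group $G=\F_2^h$ has a Cayley graph of degree $\lceil(1+\eps)\log_2|G|\rceil$ such that these graphs are expanders with respect to all $K$-convex spaces at once. The degree is optimal up to the factor $1+\eps$; the degree bound of Mendel and Naor is $\exp((\log|G|)^{1-\delta(X)})$. The proof is elementary. Its main ingredient is that local correctability of a code forces a spectral gap in every $K$-convex space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The reverse Bernstein inequality in tail spaces}
Let $X$ be a real Banach space. We identify the hypercube $\{0,1\}^n$ with $\F_2^n$, and a subset of $[n]=\{1,\dots,n\}$ with its indicator vector. A function $f:\F_2^n\to X$ has the Fourier--Walsh expansion
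\[
f(x)=\sum_{S\subset[n]}\widehat f(S)W_S(x),\qquad W_S(x)=(-1)^{\sum_{j\in S}x_j}.
\]
We write $\|f\|_p$ for the norm in $L^p(\F_2^n;X)$ with respect to the uniform probability measure. The Laplacian is
\[
\Delta f(x)=\sum_{j=1}^n\big(f(x)-f(x+e_j)\big),
\]
so that $\Delta W_S=2|S|W_S$. The \emph{tail space} $L^p_{\ge d}(X)$ consists of the functions with $\widehat f(S)=0$ for $|S|<d$. The \emph{reverse Bernstein inequality} is the estimate
\begin{equation}\label{eq:rb}
\|\Delta f\|_p\ge c\,d\,\|f\|_p\qquad\text{for all } f\in L^p_{\ge d}(X),
\end{equation}
with $c>0$ independent of $n$ and $d$. It is the dual form of a Jackson inequality, see \cite{EI23,IVX}.

The space $X$ has \emph{nontrivial type} if there are $s>1$ and $T<\infty$ such that
\[
\Big(\E\Big\|\sum_j\eps_jx_j\Big\|^2\Big)^{1/2}\le T\Big(\sum_j\|x_j\|^s\Big)^{1/s}
\]
for all finite sequences in $X$, where the $\eps_j$ are independent random signs. By Pisier's theorem \cite{Pis82} this is the same as $K$-convexity. All uniformly convex spaces have nontrivial type.

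For such $X$ and $1<p<\infty$, Mendel and Naor \cite[Theorem 5.10]{MN14} proved \eqref{eq:rb} with a power $d^{\delta}$, $\delta=\delta(X,p)<1$, in place of $d$, and asked whether one can take $\delta=1$. Ivanisvili, Vershynin and Xie \cite{IVX} showed that at the endpoint $p=1$ the inequality fails even for $X=\R$ and $d=0.499n$. Very recently Heilman and Ivanisvili \cite{HI26} disproved \eqref{eq:rb} for $X=\R$ and all $1<p<2$. For $X=\R$ and $2<p<\infty$ it holds up to a factor $\log^2 d$, by a result of Cortooms reported in \cite{HI26}. Earlier partial results are in \cite{HMO17,EI20,EI23}.

\subsection{Quotients of the hypercube by codes}
The question arose in the construction of expanders with respect to Banach spaces, and there only a special subspace of the tail space is needed. Let $C\subset\F_2^n$ be a linear code, and set
\[
L^p_C(X)=\{f:\ \widehat f(S)=0\text{ unless } S\in C\setminus\{0\}\}.
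\]
These are the mean-zero functions on the quotient group $\F_2^n/C^\perp$. On them $\Delta$ acts as the Laplacian of the Cayley graph
\[
\Gamma(C)=\mathrm{Cay}\big(\F_2^n/C^\perp;\ e_1,\dots,e_n\big),
\]
which has degree $n$ and $2^{\dim C}$ vertices. These quotients were introduced into embedding theory by Khot and Naor \cite{KN06}.

If all nonzero words of $C$ have weight at least $d$, then $L^p_C(X)\subset L^p_{\ge d}(X)$. Hence \eqref{eq:rb} with $d=n/10$, applied to a code of dimension proportional to $n$, would give graphs of logarithmic degree with an $X$-valued spectral gap. This would simplify the construction of Mendel and Naor; see \cite[Remark 7.5]{MN14} and the discussion in \cite[Section 1.3]{IVX}. Our main result is that the inequality needed for this purpose does hold, for one sequence of codes that serves all spaces and all exponents.

\begin{theorem}[Reverse Bernstein inequality on a good code]\label{thm:main}
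For every $\eps\in(0,1)$ there are linear codes $C_n\subset\F_2^n$, $n\ge1$, with $\dim C_n\ge(1-\eps)n$, such that for every Banach space $X\ne\{0\}$ and every $p\in[1,\infty]$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has nontrivial type and $1<p<\infty$.
\item[(ii)] There is $c>0$ such that for all $n$ and all $f\in L^p_{C_n}(X)$,
\[
\|\Delta f\|_p\ge c\,n\,\|f\|_p .
\]
\item[(iii)] There is $c>0$ such that for all $n$, all $f\in L^p_{C_n}(X)$ and all $t\ge0$,
\[
\|e^{-t\Delta}f\|_p\le 2e^{-ctn}\|f\|_p .
\]
\end{enumerate}
\end{theorem}

Taking $f=W_S$ in (ii) shows that $C_n$ has minimum distance proportional to $n$. Properties (ii) and (iii) pass to subcodes. By intersecting with $C_n$, we see that \emph{every} linear code of length $n$ has a subcode of codimension at most $\eps n$ with these properties. In particular, starting from Gilbert--Varshamov codes and taking $\eps$ small, we get codes of positive rate that satisfy (ii) and whose spaces $L^p_C(X)$ lie in the tail space $L^p_{\ge0.499n}(X)$ considered in \cite{IVX}.

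\subsection{Abelian super-expanders}
A family of regular graphs is an \emph{expander with respect to $X$} if there is $\gamma<\infty$ such that for every graph in the family and every $X$-valued function $f$ on its vertices,
\begin{equation}\label{eq:poincare}
\E_{x,y}\|f(x)-f(y)\|^2\le\gamma\,\E_{x\sim y}\|f(x)-f(y)\|^2 .
\end{equation}
On the left $x,y$ are independent uniform vertices, and on the right $y$ is a uniform neighbor of a uniform vertex $x$. We use the word \emph{super-expander} if this holds for every $X$ of nontrivial type. Super-expanders of bounded degree were constructed by Lafforgue \cite{Laf08,Laf09} and by Mendel and Naor \cite{MN14}.

A connected Cayley graph of $G=\F_2^h$ has degree at least $h=\log_2|G|$. For $X=\R$, degree $O(\log|G|)$ suffices for \eqref{eq:poincare}, by the existence of good codes or by the Alon--Roichman theorem \cite{AR94}. A scalar spectral gap transfers to $X$ when the unit sphere of $X$ embeds uniformly into Hilbert space \cite{Oza04}, but this condition can fail even for super-reflexive spaces \cite{Sphere26}. For a general $X$ of nontrivial type, the best degree bound that we have found in the literature is
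\[
\exp\big((\log|G|)^{1-\delta(X)}\big).
\]
It is attained by the base graphs of \cite[Lemma 1.12]{MN14}, in which the single steps of $\Gamma(C)$ are replaced by a heat kernel. Theorem~\ref{thm:main} gives the optimal order, and almost the optimal constant.

\begin{corollary}[Abelian super-expanders of logarithmic degree]\label{cor:cayley}
Let $\eps>0$. For every $h\ge1$ the group $\F_2^h$ has a Cayley graph of degree $\lceil(1+\eps)h\rceil$ such that these graphs satisfy \eqref{eq:poincare} for every Banach space $X$ of nontrivial type, with $\gamma=\gamma(X,\eps)$.
\end{corollary}

Khot and Naor \cite{KN06} used codes to find quotients of the hypercube and flat tori that embed poorly into $L^1$. We obtain the same lower bounds in every space of nontrivial type.

\begin{corollary}[Distortion of cube quotients and flat tori]\label{cor:tori}
There are linear codes $C_n\subset\F_2^n$ and lattices $\Lambda_n\subset\R^n$ such that, for every $X$ of nontrivial type, each embedding of $\Gamma(C_n)$ into $X$ has distortion at least $c(X)n$, and each embedding of the flat torus $\R^n/\Lambda_n$ into $X$ has distortion at least $c(X)\sqrt n$.
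\end{corollary}

\subsection{Spectral gaps from local correction}
Call a probability measure $\mu$ on $G=\F_2^h$ \emph{$k$-correctable} if every $s$ in its support can be written as
\[
s=g_1+\dots+g_k,
\]
where $g_1,\dots,g_k$ are random elements, not necessarily independent, each of which has law $\mu$. When $\mu$ is the law of a random generator of $\Gamma(C)$, this says that each coordinate of a codeword of $C$ is the sum of $k$ uniformly distributed coordinates. Thus $C$ is locally correctable with $k$ queries.

\begin{theorem}[Local correction implies a spectral gap]\label{thm:lcc}
Let $X$ have nontrivial type and let $1<p<\infty$. There is $B=B(X,p)$ such that for every $k$-correctable measure $\mu$ whose support generates $G=\F_2^h$, and every $f:G\to X$ of mean zero,
\[
\|f\|_p\le(2k)^{B}\,\|f-\mu*f\|_p .
\]
\end{theorem}

For example, let $G$ be the group of $b\times b$ matrices over $\F_2$, and let $\mu$ be the law of $\alpha\otimes\beta$ for independent uniform $\alpha,\beta\in\F_2^b$. This measure is $4$-correctable, because
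\begin{equation}\label{eq:rankone}
\alpha\otimes\beta=\alpha'\otimes\beta'+(\alpha+\alpha')\otimes\beta'+\alpha'\otimes(\beta+\beta')+(\alpha+\alpha')\otimes(\beta+\beta'),
\end{equation}
and we may take $\alpha',\beta'$ independent and uniform. This already gives super-expanders of degree $\exp(O(\sqrt{\log|G|}))$, with a one-page proof that uses no holomorphic semigroups.

To reach logarithmic degree we put the coordinates on the edges of a bounded degree graph and impose a locally correctable code at each vertex. Theorem~\ref{thm:lcc} loses a power of the number of queries, while the graph gains a small power of its degree. The gain wins because there are codes of rate close to $1$ whose number of queries is an arbitrarily small power of their length.

The combinatorial ingredients are known. Codes on graphs are due to Tanner \cite{Tan81} and Sipser and Spielman \cite{SS96}. Our local code is the lifted parity check code of Guo, Kopparty and Sudan \cite{GKS13}. Hemenway, Ostrovsky and Wootters \cite{HOW13} combined ordinary expanders with local codes of this kind in order to build locally correctable codes. Our graphs come from the zigzag iteration of Reingold, Vadhan and Wigderson \cite{RVW02}, which was brought to Banach spaces in \cite{MN14}. Other links between local properties of $C$ and the geometry of such Cayley graphs appear in \cite{GVZ13,IS20}; in \cite{IS20} local correction is used to bound a discrete curvature. What is new here is Theorem~\ref{thm:lcc} and the passage from local to global gaps in Proposition~\ref{prop:tanner}.

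Theorem~\ref{thm:main} does not decide \eqref{eq:rb} on the whole tail space for $X=\R$ and $p>2$. We also do not know whether random codes satisfy (ii), since our proof depends on many short words in $C_n^\perp$, or whether Corollary~\ref{cor:cayley} has an analogue for cyclic groups.

\section{Proofs}

\subsection{Type and averaging operators}
We use two classical facts, see \cite{Mau03}. If $X$ does not have nontrivial type, then it contains every $\ell_1^N$ with distortion at most $2$. If $X$ has nontrivial type, then so do $X^*$ and $L^p([0,1];X)$ for $1<p<\infty$.

For an integer $m\ge2$, let $\T_m$ be the class of Banach spaces $Y$ such that
\begin{equation}\label{eq:type}
\E\Big\|\sum_{j=1}^r\eps_jz_j\Big\|^2\le m^2r^{1-2/m}\sum_{j=1}^r\|z_j\|^2
\end{equation}
holds for all $r\ge1$, both for vectors $z_j\in Y$ and for vectors $z_j\in Y^*$. By H\"older's inequality, every space of nontrivial type belongs to some $\T_m$. The class $\T_m$ is closed under taking closed subspaces, by the Hahn--Banach theorem. It is also closed under $Y\mapsto L^2(\Omega;Y)$ for finite probability spaces $\Omega$. In particular, if $X$ has nontrivial type and $1<p<\infty$, there is $m=m(X,p)$ such that $\T_m$ contains all closed subspaces of all the spaces $L^p(\F_2^n;X)$.

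Let $G$ be a finite vector space over $\F_2$ that acts on $Y\in\T_m$ by linear isometries $\tau_g$. The operators
\[
N_g=\tfrac12(I-\tau_g),\qquad P_g=\tfrac12(I+\tau_g)
\]
are commuting projections of norm at most $1$. Since $N_{g+g'}=N_g+\tau_gN_{g'}$, we have
\begin{equation}\label{eq:triangle}
\|N_{g+g'}y\|\le\|N_gy\|+\|N_{g'}y\|.
\end{equation}
For a probability measure $\mu$ on $G$ put
\[
L_\mu=\E_{g\sim\mu}N_g,\qquad A_\mu=\E_{g\sim\mu}P_g=I-L_\mu,\qquad
\|\nabla_\mu y\|=\big(\E_{g\sim\mu}\|N_gy\|^2\big)^{1/2}.
\]
Let $\Pi_\mu$ be the average of $\tau_g$ over the subgroup generated by the support of $\mu$. We drop the subscript when the measure is clear. Note that $\|Ly\|\le\|\nabla y\|$ and $\|\nabla Ay\|\le\|\nabla y\|$.

The first lemma is a discrete-time relative of the smoothing estimates for the heat semigroup in \cite{Pis82,IVV20}.

\begin{lemma}[Smoothing]\label{lem:smooth}
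For every integer $r\ge1$, every family $(y_g)_{g\in G}$ in $Y$ and every $y\in Y$,
\begin{align}
\big\|\E_{g\sim\mu}N_gA^{r-1}y_g\big\|&\le m\,r^{-1/m}\big(\E_{g\sim\mu}\|y_g\|^2\big)^{1/2},\label{eq:div}\\
\|\nabla A^{r-1}y\|&\le m\,r^{-1/m}\|y\|.\label{eq:grad}
\end{align}
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_r$ be independent with law $\mu$, and set
\[
z_j=N_{g_j}\Big(\prod_{l\ne j}P_{g_l}\Big)y_{g_j}.
\]
By independence, $\E z_j=\E_{g\sim\mu}N_gA^{r-1}y_g$ for each $j$. The isometry $\tau_{g_j}$ sends $z_j$ to $-z_j$ and fixes $z_l$ for $l\neq j$. Hence $\|\sum_j\eps_jz_j\|=\|\sum_jz_j\|$ for every choice of signs, and \eqref{eq:type} gives
\[
\Big\|\sum_{j=1}^rz_j\Big\|\le m\,r^{1/2-1/m}\Big(\sum_{j=1}^r\|y_{g_j}\|^2\Big)^{1/2}.
\]
Taking expectations and dividing by $r$ proves \eqref{eq:div}.

The same argument applies to the adjoint action on $Y^*$. Thus for every family $(y_g^*)$ in $Y^*$,
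\[
\E_g\langle y_g^*,N_gA^{r-1}y\rangle=\big\langle \E_g N_g^*(A^*)^{r-1}y_g^*,\,y\big\rangle
\le m\,r^{-1/m}\big(\E_g\|y_g^*\|^2\big)^{1/2}\|y\|,
\]
which is \eqref{eq:grad}.
\end{proof}

\begin{lemma}[Three forms of a spectral gap]\label{lem:forms}
Let $r$ and $\kappa$ be positive integers.
\begin{enumerate}
\item[(a)] If $\|\nabla A^ry\|\le\frac12\|\nabla y\|$ for all $y\in Y$, then $\|y-\Pi y\|\le2r\|\nabla y\|$ for all $y\in Y$.
\item[(b)] If $\|y-\Pi y\|\le\kappa\|\nabla y\|$ for all $y\in Y$, and $R=(2m\kappa)^m$, then
\[
\|A^Ry\|\le\tfrac12\|y\|\quad\text{and}\quad\|y\|\le2R\|Ly\|\qquad\text{for all } y\in\ker\Pi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space $Y$ is the finite direct sum of the joint eigenspaces of $G$. On the eigenspace of a character $\chi$ the operator $A$ is multiplication by $\mu\{\chi=1\}\in[0,1]$. This number equals $1$ exactly when $\chi$ is trivial on the support of $\mu$. So $A^j\to\Pi$, and $y-\Pi y=\sum_{j\ge0}LA^jy$. It remains to sum the bounds
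\[
\|LA^jy\|\le\|\nabla A^jy\|\le2^{-\lfloor j/r\rfloor}\|\nabla y\|.
\]

(b) The kernel of $\Pi$ is invariant under $A$. By the hypothesis and \eqref{eq:grad},
\[
\|A^Ry\|\le\|A^{R-1}y\|\le\kappa\|\nabla A^{R-1}y\|\le\kappa mR^{-1/m}\|y\|=\tfrac12\|y\|.
\]
Therefore $\frac12\|y\|\le\|y-A^Ry\|=\|\sum_{j<R}A^jLy\|\le R\|Ly\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lcc}}
We prove a statement about arbitrary actions, which will be needed again below.

\begin{lemma}\label{lem:lcc}
If $\mu$ is $k$-correctable and $G$ acts by linear isometries on $Y\in\T_m$, then
\[
\|y-\Pi y\|\le2(2mk)^m\|\nabla y\|\qquad\text{for all } y\in Y.
\]
\end{lemma}

\begin{proof}
Fix $s$ in the support of $\mu$ and write $s=g_1+\dots+g_k$ as in the definition. Taking expectations in \eqref{eq:triangle} gives
\[
\|N_sz\|\le\sum_{j=1}^k\E\|N_{g_j}z\|\le k\|\nabla z\|\qquad\text{for all } z\in Y.
\]
Let $r=(2mk)^m$ and apply this to $z=A^{r-1}N_sy$, which satisfies $N_sz=z$. Using \eqref{eq:grad} for the vector $N_sy$, we get
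\[
\|N_sA^ry\|\le\|z\|\le k\|\nabla A^{r-1}N_sy\|\le km\,r^{-1/m}\|N_sy\|=\tfrac12\|N_sy\|.
\]
Square this and average over $s\sim\mu$. The result is the hypothesis of Lemma~\ref{lem:forms}(a).
\end{proof}

For Theorem~\ref{thm:lcc}, let $G$ act by translations on $Y=L^p(G;X)\in\T_m$, where $m=m(X,p)$. Then $\Pi f$ is the mean of $f$, and $2Lf=f-\mu*f$. Lemma~\ref{lem:lcc} and Lemma~\ref{lem:forms}(b) give $\|f\|_p\le R\|f-\mu*f\|_p$ for mean-zero $f$, with $R=(4m)^m(2mk)^{m^2}$. This is at most $(2k)^B$ for a suitable $B=B(m)$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We first construct graphs and local codes. We then combine them for a single class $\T_m$, and finally intersect the resulting codes over $m$.

Graphs may have loops and multiple edges. As in \cite{RVW02}, a $d$-regular graph $\Gamma$ on a finite set $V$ is given by an involution $\Rot$ of $V\times[d]$. If $\Rot(x,i)=(x',i')$, then $x'$ is the $i$-th neighbor of $x$. The \emph{edges} are the orbits of $\Rot$. Let $M_\Gamma F(x)=\E_{x'\sim x}F(x')$ be the average over the $d$ neighbors, and let $E_V$ be the operator that replaces a function on $V$ by its mean. Define
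\[
\lambda_m(\Gamma)=\sup_{Y\in\T_m}\|M_\Gamma-E_V\|_{L^2(V;Y)\to L^2(V;Y)} .
\]
The power $\Gamma^t$ is $d^t$-regular and has averaging operator $M_\Gamma^t$. Since $M_\Gamma^t-E_V=(M_\Gamma-E_V)^t$, we have $\lambda_m(\Gamma^t)\le\lambda_m(\Gamma)^t$.

\begin{lemma}[Expanders for one class]\label{lem:graphs}
For each $m\ge2$ there are integers $a\ge1$ and $D\ge2$, and $2^a$-regular graphs $\Gamma_1,\Gamma_2,\dots$, such that $\Gamma_i$ has $D^i$ vertices and $\lambda_m(\Gamma_i)\le1/2$.
\end{lemma}

\begin{proof}
Let $G$ be the group of $b\times b$ matrices over $\F_2$, with the $4$-correctable measure $\mu$ of \eqref{eq:rankone}. For $Y\in\T_m$, let $G$ act by translations on $L^2(G;Y)\in\T_m$. Here $\Pi=E_G$. By Lemma~\ref{lem:lcc} and Lemma~\ref{lem:forms}(b), there is $R$ depending only on $m$ such that
\[
\|A^{4R}-\Pi\|=\|A^{4R}(I-\Pi)\|\le2^{-4}\cdot2=\tfrac18 .
\]
The operator $A$ is the average of the translations by $\theta\,\alpha\otimes\beta$, where $\theta\in\F_2$ and $\alpha,\beta\in\F_2^b$. So $A^{4R}$ is the average of a list of $2^{4R(2b+1)}$ translations. Fix an even $b$ with $b^2/4\ge4R(2b+1)$, and repeat all entries of the list equally often so that its length becomes $d=2^{b^2/4}$. We obtain a $d$-regular Cayley graph $H$ on $D=d^4$ vertices with $\lambda_m(H)\le1/8$. Identify its vertex set with $[D]$.

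Let $\Gamma$ be a $D$-regular graph on $V$. Its zigzag product with $H$ \cite{RVW02} is a $d^2$-regular graph on $V\times[D]$ with averaging operator $M'OM'$, where $M'=I\otimes M_H$ and $O$ is composition with the involution $\Rot$ of $\Gamma$. Put $J=I\otimes E_{[D]}$. On $L^2(V\times[D];Y)$ the operators $M'$, $J$, $O$ are contractions, and $\|M'-J\|\le1/8$. Also $JOJ=M_\Gamma\otimes E_{[D]}$. Therefore
\[
\|M'OM'-E_{V\times[D]}\|\le\|M'OM'-JOJ\|+\|(M_\Gamma-E_V)\otimes E_{[D]}\|\le\tfrac14+\lambda_m(\Gamma).
\]
Let $\Gamma_1=H^2$, and let $\Gamma_{i+1}$ be the zigzag product of $\Gamma_i^2$ with $H$. These graphs have degree $d^2$, which is a power of $2$, and $\Gamma_i$ has $D^i$ vertices. By induction, $\lambda_m(\Gamma_{i+1})\le\frac14+\lambda_m(\Gamma_i)^2\le\frac12$.
\end{proof}

The next lemma is known, see \cite{GKS13}. We include the short proof.

\begin{lemma}[Lines span a small space]\label{lem:lines}
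Fix $v\ge1$ and let $q=2^\ell$. The indicator functions of the affine lines in $\F_q^v$ span a space of dimension $o(q^v)$ over $\F_2$, as $\ell\to\infty$.
\end{lemma}

\begin{proof}
The rank of a matrix does not change under a field extension. So it suffices to find $(1-o(1))q^v$ linearly independent functions $\F_q^v\to\F_q$ that sum to zero on every line. The monomials $z^{\alpha}$ with $\alpha\in\{0,\dots,q-1\}^v$ are linearly independent as functions. Write each $\alpha_j$ with $\ell$ binary digits, and fix $w$ with $2^w\ge2v$. Call $\alpha$ \emph{good} if there are $w$ consecutive positions at which the digits of all of $\alpha_1,\dots,\alpha_v$ vanish. The proportion of $\alpha$ that are not good is at most $(1-2^{-wv})^{\lfloor\ell/w\rfloor}=o(1)$.

Let $\alpha$ be good, and restrict $z^\alpha$ to a line $z=z_0+tu$, $t\in\F_q$. By Lucas' theorem, the restriction is a linear combination of powers $t^{\beta_1+\dots+\beta_v}$, where each binary digit of $\beta_j$ is at most the corresponding digit of $\alpha_j$. The sum $\sum_{t\in\F_q}t^N$ vanishes unless $N$ is a positive multiple of $q-1$.

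Suppose that $\sum_j\beta_j$ were such a multiple. Multiplication by $2$ modulo $q-1$ rotates the $\ell$ digits cyclically. Rotate all the $\beta_j$ together until the common block of zeros occupies the top $w$ positions. The resulting integers still have a positive sum that is divisible by $q-1$. But each of them is less than $q/2^w$, so their sum is less than $q/2\le q-1$, a contradiction. Hence $z^\alpha$ sums to zero on every line.
\end{proof}

\begin{proposition}[From local to global gaps]\label{prop:tanner}
Let $m\ge2$ and $\eta>0$. There is an integer $K=K(m,\eta)$ such that for every $n$ there is a subspace $U\subset\F_2^n$ with $\dim U\le\eta n$ and the following property. If $G=\F_2^n/U$ acts by linear isometries on $Y\in\T_m$, and $\mu$ is the law of the image of $e_j$ in $G$ for uniform $j\in[n]$, then
\begin{equation}\label{eq:global}
\|y-\Pi_\mu y\|\le K\|\nabla_\mu y\|\qquad\text{for all } y\in Y.
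\end{equation}
\end{proposition}

\begin{proof}
\emph{Parameters.} Take $a$, $D$ and $\Gamma_i$ from Lemma~\ref{lem:graphs}, and let $v=a(m^2+1)$. For $q=2^\ell$ put
\[
\kappa=2(2mq)^m,\qquad R=(4m\kappa)^m=(8m)^m(2mq)^{m^2},\qquad\lambda=q^{-(m^2+1)} .
\]
The numbers $a$, $D$, $v$ depend only on $m$. By Lemma~\ref{lem:lines} we can fix $\ell=\ell(m,\eta)$ so large that
\begin{equation}\label{eq:choice}
4R\lambda\le1
\end{equation}
and the lines of $\F_q^v$ span a space of dimension at most $\frac{\eta}{2D}q^v$.

If $n<q^v$, take $U=\{0\}$. Then \eqref{eq:triangle} gives
\[
\|y-\Pi_\mu y\|\le2\sum_{j=1}^n\|N_{e_j}y\|\le2q^v\|\nabla_\mu y\|.
\]
From now on $n\ge q^v$.

\emph{The code.} Let $i\ge1$ be the least integer with $D^iq^v\ge2n$, and let $\Gamma=\Gamma_i^{(m^2+1)\ell}$, with vertex set $V$. This graph has degree $q^v$, and
\[
\lambda_m(\Gamma)\le\lambda,\qquad 2n\le|V|q^v\le2Dn .
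\]
We index the neighbors of each vertex by $\F_q^v$. An edge is an orbit of size one or two in $V\times\F_q^v$, so there are at least $n$ edges. Label $n$ of them by $e_1,\dots,e_n$ and the others by $0$. Let $\sigma(x,z)\in\F_2^n$ be the label of the edge containing $(x,z)$. Define
\[
U=\operatorname{span}\Big\{\sum_{z\in\mathcal L}\sigma(x,z):\ x\in V,\ \mathcal L\text{ an affine line in }\F_q^v\Big\}.
\]
For fixed $x$ these vectors are the images of the indicators of lines under a linear map. Hence $\dim U\le|V|\cdot\frac{\eta}{2D}q^v\le\eta n$.

Let $s_{x,z}$ be the image of $\sigma(x,z)$ in $G=\F_2^n/U$, and let $H_x$ be the subgroup generated by $\{s_{x,z}:z\in\F_q^v\}$. We use the following measures on $G$:
\begin{itemize}
\item $\mu_x$ is the law of $s_{x,z}$ for uniform $z$;
\item $\nu_x$ is the law of a uniform element of $H_{x'}$, where $x'$ is a uniform neighbor of $x$;
\item $\nu$ is the law of a uniform element of $H_x$, where $x$ is a uniform vertex.
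\end{itemize}
Consider the projections
\[
Q_x=I-\Pi_{\mu_x}=2\,\E_{g\in H_x}N_g ,
\]
which have norm at most $2$. By definition,
\begin{equation}\label{eq:LQ}
2L_{\nu_x}=\E_{x'\sim x}Q_{x'},\qquad 2L_\nu=\E_{x\in V}Q_x .
\end{equation}
For $s\in H_x$ we have $N_s=N_sQ_x$, and therefore
\begin{equation}\label{eq:compare}
\|N_sy\|\le\|Q_xy\|\le2\big(\E_{g\in H_x}\|N_gy\|^2\big)^{1/2}.
\end{equation}

\emph{Step 1: the gap at one vertex.} For all $z,u\in\F_q^v$,
\[
s_{x,z}=\sum_{t\in\F_q\setminus\{0\}}s_{x,z+tu}.
\]
For $u\ne0$ this is one of the relations defining $U$, and for $u=0$ it holds because $q-1$ is odd. If $u$ is uniform, then each summand has law $\mu_x$. So $\mu_x$ is $(q-1)$-correctable, and Lemma~\ref{lem:lcc} gives
\begin{equation}\label{eq:local}
\|Q_xy\|\le\kappa\|\nabla_{\mu_x}y\|\qquad\text{for all } y\in Y.
\end{equation}
The element $s_{x,z}$ also belongs to $H_{x'}$, where $x'$ is the $z$-th neighbor of $x$. By \eqref{eq:compare},
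\[
\|\nabla_{\mu_x}y\|\le\big(\E_{x'\sim x}\|Q_{x'}y\|^2\big)^{1/2}\le2\|\nabla_{\nu_x}y\|.
\]
Thus on the closed $G$-invariant subspace $Q_xY\in\T_m$ we have $\|y\|\le2\kappa\|\nabla_{\nu_x}y\|$. In particular $\Pi_{\nu_x}$ vanishes on this subspace, and Lemma~\ref{lem:forms}(b) gives $\|y\|\le2R\|L_{\nu_x}y\|$ for $y\in Q_xY$. Now let $y\in Y$ be arbitrary. Since $Q_x$ commutes with $L_{\nu_x}$, we obtain from \eqref{eq:LQ} that
\begin{equation}\label{eq:vertex}
\|Q_xy\|\le2R\|Q_xL_{\nu_x}y\|\le4R\|L_{\nu_x}y\|=2R\,\big\|\E_{x'\sim x}Q_{x'}y\big\|.
\end{equation}

\emph{Step 2: expansion.} Define $F\in L^2(V;Y)$ by $F(x)=Q_xy$. By \eqref{eq:vertex},
\[
\|F\|_2\le2R\|M_\Gamma F\|_2\le2R\lambda\|F\|_2+2R\|\E_xF(x)\|.
\]
By \eqref{eq:choice} the first term on the right is at most $\frac12\|F\|_2$, so it can be absorbed. By \eqref{eq:LQ} we have $\E_xF(x)=2L_\nu y$, and by \eqref{eq:compare} we have $\|\nabla_\nu y\|\le\|F\|_2$. Hence
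\begin{equation}\label{eq:reverse}
\|\nabla_\nu y\|\le8R\|L_\nu y\|\qquad\text{for all } y\in Y.
\end{equation}

\emph{Step 3: the global gap.} Since $N_g^2=N_g$, we can write
\[
L_\nu A_\nu^{r-1}y=\E_{g\sim\nu}N_gA_\nu^{r-1}(N_gy).
\]
Let $r=(16mR)^m$. Apply \eqref{eq:reverse} to the vector $A_\nu^{r-1}y$, and then \eqref{eq:div} with $y_g=N_gy$:
\[
\|\nabla_\nu A_\nu^ry\|\le\|\nabla_\nu A_\nu^{r-1}y\|\le8R\,m\,r^{-1/m}\|\nabla_\nu y\|=\tfrac12\|\nabla_\nu y\|.
\]
The supports of $\nu$ and of $\mu$ both generate $G$, so $\Pi_\nu=\Pi_\mu$. By Lemma~\ref{lem:forms}(a), \eqref{eq:compare} and \eqref{eq:local},
\[
\|y-\Pi_\mu y\|\le2r\|\nabla_\nu y\|\le2r\big(\E_x\|Q_xy\|^2\big)^{1/2}\le2r\kappa\big(\E_{x,z}\|N_{s_{x,z}}y\|^2\big)^{1/2}.
\]
Each $e_j$ is the label of at most two of the $|V|q^v\ge2n$ pairs $(x,z)$, and $N_0=0$. So the last average is at most $\|\nabla_\mu y\|^2$. This proves \eqref{eq:global} with $K=\max\{2r\kappa,2q^v\}$.
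\end{proof}

We can now define the codes. For $m\ge2$ let $U_{n,m}\subset\F_2^n$ be the subspace given by Proposition~\ref{prop:tanner} with $\eta=\eps2^{-m}$, and put
\[
C_n=\Big(\sum_{m\ge2}U_{n,m}\Big)^{\perp}.
\]
Then $\dim C_n\ge(1-\eps)n$. Below $\mu$ is the law of $e_j$ for uniform $j\in[n]$, and all actions are by translations. Thus $\Delta=2nL=2n(I-A)$.

\smallskip
\emph{(i) implies (iii).} Choose $m=m(X,p)$ so that $Y=L^p_{C_n}(X)$ belongs to $\T_m$ for all $n$. Translations by elements of $U_{n,m}\subset C_n^\perp$ act trivially on $Y$, and $\Pi=0$ on $Y$. By Proposition~\ref{prop:tanner} and Lemma~\ref{lem:forms}(b), there is $R_0=R_0(m,\eps)$ with $\|A^{R_0}\|\le1/2$ on $Y$. Hence $\|A^j\|\le2\cdot2^{-j/R_0}$ for all $j$, and
\[
\|e^{-t\Delta}\|_{Y\to Y}\le e^{-2nt}\sum_{j\ge0}\frac{(2nt)^j}{j!}\|A^j\|\le2\exp\big(-2(1-2^{-1/R_0})\,tn\big).
\]

\smallskip
\emph{(iii) implies (ii).} For $f\in L^p_{C_n}(X)$ we have $f=\int_0^\infty e^{-t\Delta}\Delta f\,dt$, and $\Delta f\in L^p_{C_n}(X)$. So $\|f\|_p\le\frac{2}{cn}\|\Delta f\|_p$.

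\smallskip
\emph{(ii) implies (i).} Let $G=\F_2^n/C_n^\perp$, so that $|G|\ge2^{(1-\eps)n}$. Fix an integer $r\ge1$ and consider the function
\[
\varphi=\frac1r\sum_{j=0}^{r-1}A^j\delta_0-\frac1{|G|}\in\ell_1(G).
\]
It has sum zero. Its first term is a probability measure supported on at most $(n+1)^r$ points, and $L\varphi=(\delta_0-A^r\delta_0)/r$. So for all large $n$,
\[
\|\varphi\|_{\ell_1}\ge1,\qquad\|L\varphi\|_{\ell_1}\le2/r .
\]
Since $r$ is arbitrary, (ii) fails for $p=1$ and real-valued functions.

For $p=\infty$, let $\psi$ be the mean-zero function on $G$ with $L\psi=\sign\varphi-\E\sign\varphi$. Then $\|L\psi\|_\infty\le2$, while
\[
1\le\|\varphi\|_{\ell_1}=\sum_{x\in G}\varphi(x)L\psi(x)=\sum_{x\in G}L\varphi(x)\psi(x)\le\frac2r\|\psi\|_\infty .
\]
So (ii) fails for $p=\infty$ and real-valued functions. In both cases it then fails for every $X\neq\{0\}$.

Finally, suppose that $X$ does not have nontrivial type. Choose a linear map $T:\ell_1(G)\to X$ with $\|u\|\le\|Tu\|\le2\|u\|$, and set $f(x)=T(\tau_x\varphi)$. This is a mean-zero function on $G$, so $f\in L^p_{C_n}(X)$. At every point, $\|f(x)\|\ge1$ and $\|\Delta f(x)\|\le8n/r$. Hence (ii) fails for every $p$. This completes the proof of Theorem~\ref{thm:main}. \qed

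\subsection{Proof of Corollary~\ref{cor:cayley}}
Apply Theorem~\ref{thm:main} with $\eps/(1+\eps)$ in place of $\eps$, and let $n=\lceil(1+\eps)h\rceil$. Then $\dim C_n\ge h$. Choose a subcode $C\subset C_n$ of dimension $h$. The graph $\Gamma(C)$ is a Cayley graph of degree $n$ of the group $\F_2^n/C^\perp\cong\F_2^h$. If $f$ is an $X$-valued function on this group, then $f-\E f\in L^2_{C_n}(X)$. By (ii) and convexity,
\[
\E_{x,y}\|f(x)-f(y)\|^2\le4\|f-\E f\|_2^2\le\frac{4}{c^2n^2}\|\Delta f\|_2^2\le\frac4{c^2}\,\E_{x,j}\|f(x)-f(x+e_j)\|^2 .
\]
This is \eqref{eq:poincare} with $\gamma=4/c^2$. \qed

\subsection{Proof of Corollary~\ref{cor:tori}}
Take the codes of Theorem~\ref{thm:main} with $\eps=1/2$. By the preceding computation, the graphs $\Gamma(C_n)$ satisfy \eqref{eq:poincare} with $\gamma=\gamma(X)$. We may assume that $n$ is large. Let $\rho$ be the graph metric. A ball of radius $n/10$ has at most $\sum_{j\le n/10}\binom nj\le2^{0.47n}$ points, while the graph has at least $2^{n/2}$ vertices. So $\rho(x,y)\ge n/10$ for at least half of all pairs. If $\rho(x,y)\le\|f(x)-f(y)\|\le\mathcal D\rho(x,y)$ for all $x,y$, then \eqref{eq:poincare} gives $n^2/200\le\gamma\mathcal D^2$.

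Following \cite{KN06}, let $\Lambda_n=\{z\in\Z^n:\ z\bmod2\in C_n^\perp\}$. The subset $\Z^n/\Lambda_n$ of the flat torus $\R^n/\Lambda_n$ is the group $\F_2^n/C_n^\perp$. The shortest vectors in each of its cosets have entries in $\{0,\pm1\}$, so the metric induced by the torus is $\sqrt\rho$. Restricting an embedding of distortion $\mathcal D$ to this subset and using \eqref{eq:poincare} again, we get $n/20\le\gamma\mathcal D^2$. \qed

\end{document}
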